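\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{procedure}{Algorithm}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tran}{^{\mathsf T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ave}{\operatorname*{ave}}

\title{Learning mixtures of linear dependences beyond Gaussian covariates in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Motivated by relationships that are linear only within unobserved subpopulations, we ask whether a mixture of $K$ linear regressions on $d$ covariates can be learned efficiently without a parametric model. Earlier algorithms that handle arbitrary coefficients at a cost subexponential in $K$ require Gaussian covariates. We give an algorithm for every unknown log-concave design, and for every design, heavy tails included, that has been perturbed by Gaussian noise of inverse-polynomial size. For inverse-polynomial weights and accuracy its cost is $(dK)^{O(\log K)}$. The error distributions are unknown. At small noise the algorithm recovers the regressions and their number; at every noise level it estimates the conditional density in total variation. Its main tool converts moments of order $O(\log K)$ into a list of $(dK/\tau)^{O(\log K)}$ candidates of accuracy $\tau$, which reduces the exponent $\log^2K$ of Diakonikolas and Kane to the optimal order. We also prove that, under a smoothed product design, density estimation has statistical query complexity $K^{\Omega(\sqrt{\log K})}$. In that model, therefore, the problem is quasi-polynomial and not polynomial.
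\end{abstract}

\section{Introduction}\label{sec:intro}

Many relationships in scientific data are linear within subpopulations that the investigator cannot see. \citet{ltb} give an example from \textit{Arabidopsis thaliana} in which two genes are positively correlated in shoots and negatively correlated in roots. They distinguish the \textit{specified scenario}, where an index records the line of each observation, from the \textit{unspecified scenario}, where the index is missing, and they seek a treatment of the latter that needs no parametric model. Their $K$-lines algorithm supplies a surrogate index, but it is a local search and may miss the lines. With one covariate this can be repaired by trying the line through each pair of observations. When a gene is regressed on $d$ regulators, the same device \citep{fb} needs $d+1$ observations from one subpopulation, hence about $K^{d+1}$ trials. The underlying question is as old as switching regression \citep{qr,dv}: can the $K$ dependences be found efficiently when neither the memberships nor the distribution of the data are known?

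Algorithms with global guarantees are of two types. The first type allows non-Gaussian covariates. It includes spectral methods \citep{cl,sja}, which need linearly independent, well-conditioned coefficient vectors, and list-decodable regression \citep{kkk,ry,bkrtv}, whose cost is at least exponential in $K$. The second type allows general coefficients and assumes Gaussian covariates. Here the dependence on $K$ has fallen from exponential \citep{ll} to $\exp\{\widetilde O(\sqrt K)\}$ \citep{cls} and then to $K^{O(\log^2K)}$ \citep{dk20}. It is now polynomial, first at constant noise \citep{dk25} and very recently at every noise level \citep{cqw}.

Each type lacks what the other offers. Linear independence fails when there are more subpopulations than coefficients, and good conditioning fails when two subpopulations are similar. The fast algorithms rely on Hermite or Fourier identities of the Gaussian law, whereas real covariates are skewed, bounded, multimodal or heavy-tailed. To our knowledge, no algorithm subexponential in $K$ has been published for general coefficients even when the covariates are uniform on a cube.

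In this work we replace the Gaussian assumption by a nonparametric one: low-degree polynomials of the covariates are rarely very small. Our results answer four questions.
\begin{itemize}
\item First, is a Gaussian design needed to escape exponential cost? It is not. Theorem~\ref{thm:recover} recovers the regressions at quasi-polynomial cost under all log-concave and all smoothed designs, with no rank condition on the coefficients.
\item Second, how much do a few moments reveal? Moments of order $O(\log K)$ need not determine the mixture, but Theorem~\ref{thm:list} shows that they confine its coefficients to a computable list whose size has exponent $O(\log K)$. This order is optimal.
\item Third, must the errors be small, or their laws known? For estimating the conditional density, neither is necessary (Theorem~\ref{thm:density}).
\item Fourth, can the cost of density estimation be made polynomial, as it is for Gaussian covariates? For statistical query algorithms it cannot (Theorem~\ref{thm:lower}).
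\end{itemize}

The closest earlier work is \citet{dk20}. From it we take the plan of passing from moments to a list of candidates, of shrinking a radius around a few centers, and of fitting weights on the final list. Their list is built by fixing coordinates and showing that few values fail to make progress. Our list theorem refines that idea, with a different measure of progress and a different search. Estimating moments by regressing powers of the response is due to \citet{cl}, and \citet{cqw} also prune candidates by their residuals.

The rest of the paper is arranged as follows. Section~\ref{sec:procedure} defines the model and the procedure. Section~\ref{sec:theory} states the guarantees and the lower bound, and Section~\ref{sec:discussion} discusses what remains open. The Supplementary Material contains the proofs.

\section{Mixtures of linear dependences and a sample-level procedure}\label{sec:procedure}

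Write $q=d+1$ and $\tilde x=(1,x\tran)\tran\in\R^q$ for $x\in\R^d$. We call the graph of $x\mapsto\beta\tran\tilde x$ a \textit{line} in every dimension. The norm $\|\cdot\|$ of a vector or tensor is the Euclidean norm of its entries. The \textit{cost} of an algorithm is its number of observations plus its number of arithmetic operations and comparisons on real numbers. Constants $C$ and those implicit in $O(\cdot)$ are absolute.

\subsection{Line-membership unspecified scenario}

\begin{definition}\label{def:model}
We observe independent copies of $(X,Y)\in\R^d\times\R$, where
\begin{equation}\label{eq:model}
Y=\beta_Z\tran\tilde X+\varepsilon,\qquad (Z,\varepsilon)\text{ is independent of }X.
\end{equation}
The hidden index $Z$ takes at most $K$ values, each with probability at least $p$. Also $\|\beta_k\|\le R_0$, $|\varepsilon|\le\sigma$ and $\|X\|\le1$. The bounds $K,p,R_0,\sigma$ are known, and we may assume $K\le1/p$. The law of $X$ and the laws of $\varepsilon$ given $Z=k$ are unknown.
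\end{definition}

Selecting observations by their value of $X$ preserves \eqref{eq:model}. So $\|X\|\le1$ is only a normalization: one rescales and discards the observations outside the unit ball. Unbounded errors are treated in Remark~\ref{rem:tails}. Throughout the algorithm, $s$ is the least positive integer with
\[
2^s>K(s+1),\qquad\text{so that } s=O(\log 2K).
\]

\subsection{Spread designs}

For a polynomial $f$ on $\R^d$, put $\|f\|_\infty=\sup_{\|x\|\le1}|f(x)|$.

\begin{definition}\label{def:spread}
Let $\kappa\ge2$ and $\theta=p^2/4$. The design is \textit{$\kappa$-spread} if, for $1\le j\le2s$ and every nonzero polynomial $f$ of degree at most $j$,
\[
\Prob\{|f(X)|\le\kappa^{-j}\|f\|_\infty\}\le\theta.
\]
\end{definition}

The procedure needs to know only a valid $\kappa$. A polynomially large value suffices for a wide class of designs.

\begin{proposition}\label{prop:spread}
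Let $0<\eta\le1$. Suppose that the law of $X$ is a mixture, possibly infinite, whose components are log-concave with covariance at least $\eta^2I$, apart from components of total weight at most $\theta/4$. If $\Prob(\|X\|\le1)\ge1/2$, then the law of $X$ given $\|X\|\le1$ is $\kappa$-spread with $\kappa=Cs\,d^{3/2}p^{-3}\eta^{-1}$.
\end{proposition}

Every isotropic log-concave vector, divided by $\sqrt{2d}$, satisfies the hypothesis with $\eta=(2d)^{-1/2}$. So does, after rescaling, a \textit{smoothed} design $X_0+\eta G$, where $G$ is standard Gaussian and $X_0$ is an arbitrary independent vector. The vector $X_0$ may be discrete, may have dependent coordinates, and need have no moments. Multivariate $t$ distributions are also covered, as scale mixtures of Gaussians.

\subsection{Candidate lists from moments}

The moments of a distribution with few atoms reveal a low-dimensional space that nearly contains the tensor powers of the atoms. The next theorem finds all points with that property.

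\begin{theorem}\label{thm:list}
Let $q,s\ge1$ be any integers, let $0<\tau\le1/2$, and let $U$ be a subspace of $(\R^{q+1})^{\otimes s}$ with $\dim U<2^s$. From a basis of $U$ one can compute, in $(2^sq/\tau)^{O(s)}$ operations, a list $\cL\subset\R^q$ with the following property. If $w\in[-1,1]^q$ and
\begin{equation}\label{eq:near}
\dist\{(1,w)^{\otimes s},U\}\le\tau^s/4,
\end{equation}
then some $\widehat w\in\cL$ satisfies $\max_j|\widehat w_j-w_j|\le12\tau$.
\end{theorem}

\begin{remark}
For $\dim U=k$ we may take $s=\lfloor\log_2k\rfloor+1$, and the list has size $(kq/\tau)^{O(\log k)}$. The exponent in \citet[Theorem 1]{dk20} is $O(s^2k^{1/s})$, which is at best $O(\log^2k)$; their base does not involve $q$. The order $s$ of our exponent cannot be improved. Indeed, let $m=\lfloor s/5\rfloor\le q$. The powers $(1,w)^{\otimes s}$ with $w\in[-1,1]^m\times\{0\}$ span a space of dimension $\binom{s+m}{m}<2^s$, and covering these $w$ takes at least $(12\tau)^{-m}$ points.
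\end{remark}

The proof shows that fewer than $s$ well-chosen coordinates of $w$ determine all the others, up to $12\tau$, by a majority vote. Guessing those coordinates on a grid would need precision about $\tau^s$ and would give the exponent $s^2$. However, the vote depends only on the signs of a few polynomials in those coordinates, and we enumerate the sign patterns instead.

\subsection{The algorithm and a data-driven number of lines}

The algorithm keeps a set $\cV$ of at most $K$ centers such that every $\beta_k$ is within $R$ of a center. Each round halves $R$. It labels an observation only when the covariate alone guarantees that the label is right, so labelling introduces no selection bias.

\begin{procedure}\label{alg}
Given a target accuracy $r>0$, put $T=\max\{1,\lceil\log_2(R_0/r)\rceil\}$, $R=2^Tr$ and $\cV=\{0\}$. Repeat the following $T$ times, with $\rho=R/(24\kappa)$.
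\begin{itemize}
\item \textit{Grouping step.} Join two centers if their distance is at most $6\kappa R$, and call the connected components \textit{groups}. Let
\begin{equation}\label{eq:good}
\mathcal G=\{x:|(v-v')\tran\tilde x|>6R\text{ for all centers }v,v'\text{ in different groups}\}.
\end{equation}
Draw fresh observations and keep those with $X\in\mathcal G$. Assign each to the group of a center $v$ that minimizes $|Y-v\tran\tilde X|$.
\item \textit{Listing step.} Within each group, estimate moments of the coefficients by regressing the first $2s$ powers of the residual on polynomials in $X$. Apply Theorem~\ref{thm:list} to obtain candidates of accuracy $\rho$, as detailed in Lemma~\ref{lem:group}.
\item \textit{Pruning step.} Keep a candidate $v$ if $|Y-v\tran\tilde X|\le4\rho$ for a fraction at least $p/2$ of fresh observations. Replace $\cV$ by a maximal set of kept candidates with pairwise distances greater than $10\kappa\rho$, and replace $R$ by $R/2$.
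\end{itemize}
Output $\cV$. Its size is the estimated number of lines.
\end{procedure}

\section{Guarantees and a lower bound}\label{sec:theory}

In Sections~\ref{sec:rec} and~\ref{sec:dens} the data follow Definition~\ref{def:model}, the design is $\kappa$-spread, and $0<\alpha\le1/2$.

\subsection{Recovery of the lines and the memberships}\label{sec:rec}

\begin{theorem}\label{thm:recover}
Let $r>0$ and $r\ge12\kappa\sigma$. Algorithm~\ref{alg} can be run at cost
\[
(d\kappa/p)^{O(\log2K)}\;T\log(T/\alpha)
\]
so that the following holds with probability at least $1-\alpha$. Every $\beta_k$ is within $r$ of a point of $\cV$, every point of $\cV$ is within $r$ of some $\beta_k$, and $|\cV|$ is at most the number of distinct $\beta_k$. The two numbers are equal if distinct $\beta_k$ are more than $2r$ apart.
\end{theorem}

For an isotropic log-concave design with $1/p$ polynomial in $K$, Proposition~\ref{prop:spread} makes the cost $(dK)^{O(\log K)}$, times a factor nearly linear in $\log(R_0/r)$. The same holds for smoothed designs when $1/\eta$ is polynomial. With more separation, the unspecified scenario reduces to the specified one.

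\begin{corollary}\label{cor:labels}
Suppose also that $\|\beta_k-\beta_l\|>(6\kappa+2)r$ for $k\ne l$. On the event of Theorem~\ref{thm:recover}, form $\mathcal G$ by \eqref{eq:good} from the output, with $R=r$. Then $\Prob(X\in\mathcal G)\ge7/8$, and for every fresh observation with $X\in\mathcal G$ the line with the smallest absolute residual identifies $Z$ without error. If $\sigma=0$, a further $O\{(d+\log(K/\alpha))/p\}$ observations determine all $\beta_k$ exactly, with probability at least $1-\alpha$.
\end{corollary}

Thus any statistic that needs the index can be computed on this subsample. Examples are least squares within each class and the specified generalized correlation square of \citet{ltb}.

\subsection{Estimation of the conditional density at every noise level}\label{sec:dens}

When the errors are large the lines overlap, but the conditional density $f(y\mid x)$ can still be learned. No separation is assumed.

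\begin{theorem}\label{thm:density}
Suppose that $\sigma>0$ and that, for a known $B$, each error law has a density $g_k$ with
\begin{equation}\label{eq:bv}
\int|g_k(z-u)-g_k(z)|\,dz\le B|u|/\sigma\qquad(u\in\R).
\end{equation}
Let $0<\epsilon<1$, and let $T$ correspond to $r=12\kappa\sigma$. At cost
\[
\{d\kappa B/(p\epsilon)\}^{O(\log2K)}\;T\log(T/\alpha)
\]
one can compute a conditional density $\widehat f$ such that, with probability at least $1-\alpha$,
\begin{equation}\label{eq:loss}
\E_X\int|\widehat f(y\mid X)-f(y\mid X)|\,dy\le\epsilon.
\end{equation}
\end{theorem}

\begin{remark}\label{rem:tails}
Suppose that the errors are unbounded with $\Prob(|\varepsilon|>u\sigma_0\mid Z)\le2e^{-u}$, as for Gaussian errors, and that $n$ observations are used. Put $\sigma=\sigma_0\log(2n/\alpha)$. Except with probability $\alpha$, the sample coincides with one in which each error law is conditioned on $[-\sigma,\sigma]$. Both theorems then apply, with a logarithmic loss in $r$ and $B$.
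\end{remark}

\subsection{Polynomial cost is not attainable by statistical queries}

A \textit{statistical query algorithm} \citep{kearns} chooses functions $\psi$ with values in $[-1,1]$, adaptively, and receives $\E\psi(X,Y)$ up to an adversarial error of at most a given \textit{tolerance}. The model covers methods that use the data through averages, including the procedures above.

\begin{theorem}\label{thm:lower}
There is $c>0$ such that for infinitely many $K$ the following holds. There are a known product design in dimension $d\le K$, which is $K^{O(1)}$-spread, and a family of mixtures of $K$ equally weighted lines. The errors are Gaussian with a known standard deviation $\sigma_0$, and $\|\beta_k\|\le K\sigma_0$. Any statistical query algorithm that attains \eqref{eq:loss} with $\epsilon=1/(6K)$, with probability at least $1/2$ for each member of the family, makes more than $K^{c\sqrt{\log K}}$ queries or uses tolerance below $K^{-c\sqrt{\log K}}$.
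\end{theorem}

Theorem~\ref{thm:density} and Remark~\ref{rem:tails} learn this family at cost $K^{O(\log K)}$. With standard Gaussian covariates, the same task has polynomial cost \citep{cqw}.

\section{Discussions}\label{sec:discussion}

Mixtures of many linear dependences can be learned far below exponential cost with no parametric model for the covariates or the errors. The results concern worst-case complexity. We have not implemented the procedure and do not expect it to be practical as it stands.

Three limitations remain. The exponents $\sqrt{\log K}$ and $\log K$ do not match. The lower bound concerns density estimation under a smoothed design, so it leaves open whether log-concave designs, or the small-noise problem of Theorem~\ref{thm:recover}, admit polynomial algorithms. Finally, we assume a lower bound on the weights and independence of $Z$ and $X$. The latter is standard for mixtures of regressions, but it gives up the symmetry between response and covariate that \citet{ltb} retain for two variables.

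\clearpage
\begin{center}\Large Supplementary Material\end{center}
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}

\section{Proofs}

We use Bernstein's classical growth inequality: a real polynomial $g$ of degree at most $j$ satisfies $|g(z)|\le\max_\pm|z\pm\sqrt{z^2-1}|^j\,\|g\|_\infty$ for complex $z$, where $\|g\|_\infty=\max_{[-1,1]}|g|$. In particular,
\begin{equation}\label{eq:growth}
|g(z)|\le(2|z|)^j\|g\|_\infty\quad(z\in\R,\ |z|\ge1),\qquad
|g(z)|\le3^j\|g\|_\infty\quad(z\in\mathbb C,\ |z|=1).
\end{equation}
We also use that an affine function $f(x)=u\tran\tilde x$ satisfies $\|u\|\le\|f\|_\infty\le\sqrt2\|u\|$.

\subsection{Proof of Proposition~\ref{prop:spread}}

We need two published facts.
\begin{enumerate}
\item[(i)] An isotropic log-concave density $\varphi$ on $\R^d$ satisfies $\varphi(z)\ge e^{-Cd}\sup\varphi$ for $\|z\|\le1/9$ \citep[Theorem 5.14]{lv}.
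\item[(ii)] If $X$ is log-concave and $f\neq0$ has degree at most $j$, then $\Prob\{|f(X)|\le a\}\le Cj\{a/\E|f(X)|\}^{1/j}$ \citep[Theorem 8]{cw}.
\end{enumerate}
Put $\theta'=\theta/4$, and let $f$ have degree at most $j\le2s$ with $\|f\|_\infty=1$. It suffices to prove
\begin{equation}\label{eq:comp}
\Prob\{\|X\|\le1,\ |f(X)|\le\kappa^{-j}\}\le\theta'
\end{equation}
when $X$ is log-concave with mean $\mu$ and covariance $\Sigma\succeq\eta^2I$. Indeed, the mixture then gives this event probability at most $\theta/2$, and conditioning at most doubles it.

We may assume $\Prob(\|X\|\le1)>\theta'$. By Chebyshev's inequality, some point $x$ of the unit ball has $\|\Sigma^{-1/2}(x-\mu)\|\le\sqrt{d/\theta'}$. Hence all points of the unit ball have $\|\Sigma^{-1/2}(x-\mu)\|\le L$, where $L=\sqrt{d/\theta'}+2/\eta$. Pass to coordinates in which $X$ is isotropic, with density $\varphi$. There $|f|$ reaches $1$ in the centered ball of radius $L$. By \eqref{eq:growth} along a line through the origin, some $z$ with $\|z\|\le1/9$ has $|f(z)|\ge(18L)^{-j}$.

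Let $0\le t\le1/(2d)$ and $x=(1-t)x'+tz$. Log-concavity and (i) give
\[
\varphi(x)\ge\varphi(x')^{1-t}\varphi(z)^t\ge e^{-C/2}\varphi(x').
\]
Since $(1-t)^{-d}\le2$, the density of $(1-t)X+tz$ is at most $C\varphi$. The function $g(t)=\E f\{(1-t)X+tz\}$ is a polynomial of degree at most $j$. It is bounded by $C\E|f(X)|$ on $[0,1/(2d)]$, and $g(1)=f(z)$. So \eqref{eq:growth} gives $|f(z)|\le C(8d)^j\E|f(X)|$, and therefore $\E|f(X)|\ge C^{-1}(144dL)^{-j}$. By (ii), the probability in \eqref{eq:comp} is at most $CjdL/\kappa$. This is at most $\theta'$ for the stated $\kappa$. \qed

\subsection{Proof of Theorem~\ref{thm:list}}

Index the coordinates of $\R^{q+1}$ by $0,\dots,q$. For a tensor $S$, let $D_jS$ be the slice obtained by setting its first index to $j$. Then $\|S\|^2=\sum_j\|D_jS\|^2$, and $D_j(1,w)^{\otimes m}=w_j(1,w)^{\otimes(m-1)}$ with $w_0=1$.

For $0\le l\le s$, a word $J=(j_1,\dots,j_l)\in\{1,\dots,q\}^l$ and $c\in\R^l$, define a quadratic form on $U$ by
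\[
Q_{J,c}(S)=\sum_{i=1}^l\tau^{-2(l-i+1)}\|(D_{j_i}-c_iD_0)D_0^{i-1}S\|^2.
\]
For a quadratic form on $U$, let $n_+$ be the largest dimension of a subspace on which it is positive definite. Put
\begin{align*}
N(J,c)&=n_+\big\{\|D_0^lS\|^2-Q_{J,c}(S)\big\},\\
N_h(J,c;j,u)&=n_+\big\{h^2\|D_0^{l+1}S\|^2-Q_{J,c}(S)-\|(D_j-uD_0)D_0^lS\|^2\big\},
\end{align*}
the latter for $l<s$, $h>0$, $1\le j\le q$ and $u\in[-1,1]$. The empty word has $N=\dim U$. The weights in $Q$ are chosen so that
\begin{equation}\label{eq:recursion}
N\{(J,j),(c,u)\}=N_\tau(J,c;j,u).
\end{equation}

\medskip\noindent\textit{Step 1: separated values share the dimension.} We claim that
\begin{equation}\label{eq:share}
N_h(J,c;j,u)+N_h(J,c;j,u')\le N(J,c)\qquad\text{if }|u-u'|\ge6h.
\end{equation}
Let $E,E'$ be subspaces attaining the two terms on the left. Take $S\in E$ and $S'\in E'$, not both zero. Put $A=D_0^{l+1}S$, $A'=D_0^{l+1}S'$ and $a=\|A\|+\|A'\|$. Positive definiteness on $E$ gives
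\[
Q_{J,c}(S)^{1/2}\le h\|A\|,\qquad\|D_jD_0^lS-uA\|\le h\|A\|,
\]
and $A\ne0$ unless $S=0$. The same holds for $S'$, so $a>0$. Since $Q_{J,c}^{1/2}$ is a seminorm, $Q_{J,c}(S+S')^{1/2}\le ha$.

The matrix $\left(\begin{smallmatrix}1&1\\u&u'\end{smallmatrix}\right)$ has operator norm at most $2$ and determinant $u'-u$. Its least singular value is therefore at least $3h$. Keeping only the slices $0$ and $j$, we obtain
\[
\|D_0^l(S+S')\|\ge\|(A+A',\,uA+u'A')\|-ha\ge(3/\sqrt2-1)ha>ha.
\]
Hence $S+S'\ne0$, so the sum $E+E'$ is direct, and the form defining $N(J,c)$ is positive definite on it. This proves \eqref{eq:share}.

\medskip\noindent\textit{Step 2: the true coordinates leave a positive count.} Let $w$ satisfy \eqref{eq:near}, and write $w_J=(w_{j_1},\dots,w_{j_l})$. Let $S$ be the projection of $(1,w)^{\otimes s}$ on $U$, and put $\delta=\tau^s/4$. The operators in $Q_{J,w_J}$ annihilate $(1,w)^{\otimes s}$ and have norm at most $\sqrt2$. Thus
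\[
Q_{J,w_J}(S)\le2\delta^2\sum_{i=1}^l\tau^{-2i}\le\tfrac14,\qquad\|D_0^lS\|\ge1-\delta>\tfrac12.
\]
So $N(J,w_J)\ge1$ for every word of length at most $s$.

\medskip\noindent\textit{Step 3: a majority vote.} Start from the empty word. While some $j$ has $N_\tau(J,w_J;j,w_j)\le N(J,w_J)/2$, append that $j$ to $J$. By \eqref{eq:recursion}, each extension at least halves the count. Since $\dim U<2^s$, Step 2 forces the process to stop at a word $J$ of length $l<s$. For this word,
\begin{equation}\label{eq:majority}
N_\tau(J,w_J;j,w_j)>N(J,w_J)/2\qquad\text{for every }j.
\end{equation}
Let $\Gamma$ be the set of multiples of $\tau$ in $[-1,1]$. Call $u\in\Gamma$ a \textit{winner} for $(J,c,j)$ if $N_{2\tau}(J,c;j,u)>N(J,c)/2$. If $|u-w_j|\le\tau$, the triangle inequality shows that a subspace attaining $N_\tau(J,w_J;j,w_j)$ is also admissible for $N_{2\tau}(J,w_J;j,u)$. By \eqref{eq:majority}, a winner therefore exists for each $(J,w_J,j)$. Also $N_{2\tau}(J,w_J;j,w_j)>N(J,w_J)/2$, so by \eqref{eq:share} every winner is within $12\tau$ of $w_j$.

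\medskip\noindent\textit{Step 4: enumeration.} Fix a word $J$ of length $l<s$. The counts $N(J,c)$ and $N_{2\tau}(J,c;j,u)$, for $j\le q$ and $u\in\Gamma$, are the numbers of positive eigenvalues of $O(q/\tau)$ symmetric matrices. These have order less than $2^s$, and their entries are polynomials of degree at most two in $c$. Descartes' rule of signs is exact for polynomials with only real roots. Hence all the counts are determined by the signs of the coefficients of the characteristic polynomials. These coefficients are $O(2^sq/\tau)$ polynomials in $c\in\R^l$ of degree at most $2^{s+1}$, and can be computed by interpolation.

The sign vectors realized on $\R^l$ by $M$ polynomials of degree at most $D$ can be listed in $M^{l+1}D^{O(l)}$ operations \citep[Theorem 13.22]{bpr}. Do this for each of the at most $sq^s$ words. For each sign vector under which every $j$ has a winner, put one vector of winners into $\cL$. The total cost is $(2^sq/\tau)^{O(s)}$. The word from Step 3, with the sign vector realized at $c=w_J$, supplies the required $\widehat w$. \qed

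\subsection{Two lemmas on the listing step}

Let $e_1\in\R^q$ be the coordinate vector of the intercept, so that $e_1\tran\tilde x=1$. We absorb the error into the intercept. The coefficients then lie on $K$ parallel segments, which is why the error laws need not be known.

\begin{lemma}\label{lem:moments}
Suppose that we observe copies of $(X,V)$ with $V=w\tran\tilde X$ and $\|X\|\le1$. Here $w=w_Z+\xi e_1$, the pair $(Z,\xi)$ is independent of $X$, $\|w\|\le1$, and $Z$ takes at most $K$ values, each with probability at least $p$. Suppose also that
\[
\Prob\{|f(X)|>\kappa^{-j}\|f\|_\infty\}\ge1/2
\]
for nonzero $f$ of degree at most $j$, $1\le j\le2s$. For $0<\zeta<1$ one can compute a list at cost $\{d\kappa/(p\zeta)\}^{O(s)}\log(1/\alpha)$. With probability at least $1-\alpha$ it contains, for every $k$, a point within $\zeta$ of $w_k+\xi_ke_1$, for some $\xi_k$ in the support of $\xi$ given $Z=k$.
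\end{lemma}

\begin{proof}
For a symmetric tensor $A$ of order $j\ge1$, put $f_A(x)=\langle A,\tilde x^{\otimes j}\rangle$. We first show that
\begin{equation}\label{eq:norms}
\|A\|\le(17\sqrt q)^j\|f_A\|_\infty.
\end{equation}
By \eqref{eq:growth} and Cauchy's estimate along lines through the origin, each homogeneous part of $f_A$ is bounded on the unit ball by $3^j\|f_A\|_\infty$. Hence $F(z)=\langle A,z^{\otimes j}\rangle$ is bounded on the unit ball of $\R^q$ by $(j+1)3^j\|f_A\|_\infty\le6^j\|f_A\|_\infty$. With independent uniform signs $\omega_l$, polarization gives
\[
A_{i_1\dots i_j}=\frac1{j!}\,\E\Big\{\omega_1\cdots\omega_j\,F\Big(\sum_l\omega_le_{i_l}\Big)\Big\}.
\]
So each of the $q^j$ entries is at most $(6e)^j\|f_A\|_\infty$ in absolute value, which proves \eqref{eq:norms}.

Put $M_j=\E w^{\otimes j}$ and $\phi=\tilde X^{\otimes j}$. Regard $H_j=\E(\phi\phi\tran)$ as an operator on symmetric tensors. Independence gives $\E(V^j\phi)=H_jM_j$. The hypothesis and \eqref{eq:norms} give
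\[
H_j\succeq\lambda I,\qquad\lambda=\tfrac12(17\kappa\sqrt q)^{-4s}\qquad(j\le2s).
\]
Suppose that the sample versions of $H_j$ and $\E(V^j\phi)$ have error at most $\gamma'\le\lambda/2$ in norm. Since $\|M_j\|\le1$, the least squares estimate then satisfies $\|\widehat M_j-M_j\|\le4\gamma'/\lambda$. All entries being averaged are bounded by $2^{s}$. By Hoeffding's inequality, $(2q)^{O(s)}\gamma'^{-2}\log(1/\alpha)$ observations achieve this for all $j\le2s$.

Let $W=(1,w)^{\otimes s}$ and $M=\E(WW\tran)$. Each entry of $M$ is $1$ or an entry of some $M_j$ with $j\le2s$. We thus obtain a symmetric estimate $\widehat M$ with operator-norm error at most any prescribed $\gamma\in(0,1)$, at cost $(d\kappa)^{O(s)}\gamma^{-2}\log(1/\alpha)$. For fixed $k$, the tensor $(1,w_k+\xi e_1)^{\otimes s}$ is a polynomial of degree at most $s$ in $\xi$. So $M$ has rank at most $K(s+1)<2^s$.

Let $U$ be spanned by the top $K(s+1)$ eigenvectors of $\widehat M$, or by all of them if there are fewer. (A numerical eigendecomposition is exact for a nearby matrix, so its error can be included in $\gamma$.) By Weyl's inequality the remaining eigenvalues are at most $\gamma$. Hence $a\tran Ma\le2\gamma$ for unit vectors $a\perp U$. Summing over an orthonormal basis of $U^\perp$ gives
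\[
\E\{\dist(W,U)^2\mid Z=k\}\le2\gamma(q+1)^s/p.
\]
Take $\tau=\zeta/(12\sqrt q)$, and choose $\gamma$ so that the right side equals $(\tau^s/4)^2$. For each $k$, some $w_k+\xi_ke_1$ then satisfies \eqref{eq:near}. Theorem~\ref{thm:list} completes the proof.
\end{proof}

\begin{lemma}\label{lem:group}
Assume Definitions~\ref{def:model} and~\ref{def:spread}. Let $|\cV|\le K$, $R\ge\sigma$ and $0<\rho\le R$. Suppose that each $\beta_k$ is within $R$ of a center $v(k)\in\cV$.
\begin{enumerate}
\item[(a)] We have $\Prob(X\in\mathcal G)\ge7/8$. When $X\in\mathcal G$, the grouping step assigns the observation to the group of $v(Z)$.
\item[(b)] One can compute a list at cost $\{d\kappa R/(p\rho)\}^{O(s)}\log(1/\alpha)$. With probability at least $1-\alpha$ it contains, for every $k$, a point within $\rho$ of $\beta_k+\varepsilon_ke_1$, for some $|\varepsilon_k|\le\sigma$.
\end{enumerate}
\end{lemma}

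\begin{proof}
(a) Centers in different groups are more than $6\kappa R$ apart. By Definition~\ref{def:spread} with $j=1$, each such pair violates the inequality in \eqref{eq:good} with probability at most $\theta$. So $\Prob(X\notin\mathcal G)\le K^2\theta/2\le1/8$. We always have
\[
|Y-v(Z)\tran\tilde X|\le\sqrt2R+\sigma<3R.
\]
If $X\in\mathcal G$, every center in another group therefore has absolute residual greater than $3R$.

(b) Fix a group that contains some $v(k)$, and a center $v_0$ in it. By (a), an observation is assigned to this group exactly when $X\in\mathcal G$ and $v(Z)$ is in the group. This is the intersection of an event about $X$ and an event about $Z$, and it has probability at least $7p/8$. Conditionally on it, $(Z,\varepsilon)$ is still independent of $X$, and each remaining value of $Z$ has probability at least $p$. The conditional design satisfies the hypothesis of Lemma~\ref{lem:moments}, because $1-1/8-\theta\ge1/2$.

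Put $D=8K\kappa R$. Then
\[
(Y-v_0\tran\tilde X)/D=w\tran\tilde X,\qquad w=(\beta_Z-v_0+\varepsilon e_1)/D,
\]
and $\|w\|\le\{2R+6(K-1)\kappa R\}/D\le1$. Apply Lemma~\ref{lem:moments} with $\zeta=\rho/D$ and failure probability $\alpha/(2K)$, and map its list back by $w\mapsto v_0+Dw$. If that lemma needs $n_0$ observations, draw $O\{(n_0+\log(K/\alpha))/p\}$. By Chernoff's bound, all groups containing some $v(k)$ then receive $n_0$, except with probability $\alpha/2$. Ignore any group that receives fewer, and take the union of the lists.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:recover} and Corollary~\ref{cor:labels}}

We show by induction that each round starts with $|\cV|\le K$ and with every $\beta_k$ within $R$ of $\cV$. This holds initially since $R\ge R_0$. In each round $R\ge2r\ge24\kappa\sigma$, so $\sigma\le\rho$. By Lemma~\ref{lem:group}, the list contains for each $k$ a point $v_k$ with $\|v_k-\beta_k\|\le2\rho$.

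Put $\pi(v)=\Prob(|Y-v\tran\tilde X|\le4\rho)$. When $Z=k$, the absolute residual of $v_k$ is at most $2\sqrt2\rho+\sigma<4\rho$. Hence $\pi(v_k)\ge p$. If instead $\|v-\beta_k\|\ge5\kappa\rho$ for all $k$, then
\[
\pi(v)\le\max_k\Prob\{|(\beta_k-v)\tran\tilde X|\le5\rho\}\le\theta\le p/4.
\]
By Hoeffding's inequality, a fresh sample estimates $\pi$ on the whole list with error less than $p/4$, within the stated cost. Then every $v_k$ is kept, and every kept candidate is at distance less than $5\kappa\rho$ from some $\beta_k$.

Two new centers are more than $10\kappa\rho$ apart, so they cannot be that close to the same $\beta_k$. Their number is therefore at most the number of distinct $\beta_k$. By maximality, each $\beta_k$ is within $2\rho+10\kappa\rho\le12\kappa\rho=R/2$ of a new center. This completes the induction. In the last round $R/2=r$ and $5\kappa\rho<r$, which gives both distance bounds. If distinct $\beta_k$ are more than $2r$ apart, they need distinct centers, so the two numbers agree. Allowing failure probability $\alpha/T$ per round and using $R/\rho=24\kappa$ gives the cost. This proves the theorem.

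Under the hypothesis of the corollary, the centers correspond one-to-one to the $\beta_k$ and are more than $6\kappa r$ apart. Every group is then a single center, and Lemma~\ref{lem:group}(a) gives the first assertion. Now let $\sigma=0$. For any proper subspace of $\R^q$, a fresh observation has $Z=k$, $X\in\mathcal G$ and $\tilde X$ outside the subspace with probability at least $p(7/8-\theta)\ge p/2$. By Chernoff's bound, the stated number of observations gives a spanning set of labelled vectors $\tilde X$ in each class. The equations $Y=\beta_k\tran\tilde X$ then determine $\beta_k$. \qed

\subsection{Proof of Theorem~\ref{thm:density}}

Taking $u=2\sigma$ in \eqref{eq:bv} shows that $B\ge1$. Also $g_k\le B/\sigma$ almost everywhere, since $\int_z^{z+u}g_k=\int_{-\infty}^z\{g_k(y+u)-g_k(y)\}\,dy$. Put $h=\sigma\epsilon^2/(72KB^2)$. Run Algorithm~\ref{alg} with $r=12\kappa\sigma$, and then apply Lemma~\ref{lem:group}(b) with $R=r$ and $\rho=h$. For each $k$, the resulting list $\cL$ contains a vector whose slope is within $h$ of that of $\beta_k$ and whose intercept is within $2\sigma$ of that of $\beta_k$.

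Consider the dictionary of uniform conditional densities on the intervals
\[
v\tran\tilde x+[mh,(m+1)h),\qquad v\in\cL,\quad m\in\mathbb Z,\quad|m|\le3\sigma/h+1.
\]
In the $k$th component of $f$, replace the slope by its approximation. This costs at most $Bh/\sigma$ in $L^1(dy)$. Relative to the candidate's line, the error density is now a translate of $g_k$ supported in $[-3\sigma,3\sigma]$. Replacing it by its averages over the bins costs at most $h^{-1}\int_{-h}^hB|u|\sigma^{-1}du=Bh/\sigma$. We obtain a convex combination $f^*$ of dictionary elements with $\|f^*-f\|_1\le2Bh/\sigma$ for every $x$. Both densities lie between $0$ and $B/\sigma$. So $\|f^*-f\|_2^2\le2\gamma$, where $\gamma=B^2h/\sigma^2$.

For weights $\lambda$ in the simplex, let $f_\lambda$ be the corresponding combination. Up to a constant, $\E_X\|f_\lambda-f\|_2^2$ equals
\[
\E\Big\{\int f_\lambda(y\mid X)^2dy-2f_\lambda(Y\mid X)\Big\}.
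\]
This is a convex quadratic function of $\lambda$, built from means of variables in $[0,1/h]$. Estimate each mean within $\gamma$ on fresh observations, so that the empirical objective is uniformly within $3\gamma$ of the true one. Minimize it within $\gamma$ by the Frank--Wolfe method. Both tasks have cost polynomial in the dictionary size and $1/(h\gamma)$, times $\log(1/\alpha)$. The result satisfies $\E_X\|\widehat f-f\|_2^2\le9\gamma$.

Finally, $f(\cdot\mid x)$ is supported on a set of length at most $2K\sigma$. By the Cauchy--Schwarz inequality,
\[
\E_X\|\widehat f-f\|_1=2\,\E_X\int(f-\widehat f)_+\,dy\le2\sqrt{2K\sigma\cdot9\gamma}=\epsilon.
\]
Dividing $\alpha$ among the three stages gives the stated probability and cost. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

Hiding a parity in a mixture is a familiar device \citep[see][]{cm}, and the counting of queries follows \citet{bfjkmr}. The extra difficulty is that smoothing exposes which coordinates are used. We conceal them with a code.

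\medskip\noindent\textit{The family.} Let $\ell$ be a large integer, and put
\[
m=\ell^2,\qquad K=2^{2m-1},\qquad d=m2^\ell,\qquad\sigma_0=1/m,\qquad\eta=1/(m^2K).
\]
Let $\mathbb F$ be the field with $2^\ell$ elements. Let $\mathcal C\subset\mathbb F^m$ be the Reed--Solomon code formed by evaluating the polynomials of degree less than $\ell$ at $m$ distinct points. It has $2^m$ elements and $2^{\ell^3-\ell^2}$ cosets. Any $\ell$ coordinates of a uniform element of a coset are independent and uniform.

The covariates are $X_{l,a}=S_{l,a}(1+\eta U_{l,a})$ for $1\le l\le m$ and $a\in\mathbb F$. Here the $S_{l,a}$ are uniform signs, the $U_{l,a}$ are uniform on $[-1,1]$, and all are independent. For a coset $A$, let
\[
Y=\sum_{l=1}^m\omega_lX_{l,i_l}+\varepsilon,\qquad\varepsilon\sim N(0,\sigma_0^2),
\]
where $i$ is uniform on $A$ and $\omega$ is uniform on the sign vectors with $\prod_l\omega_l=1$. This is a mixture of $K$ equally weighted lines. Denote its conditional density by $f_A$ and its expectation by $\E_A$.

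After division by $2\sqrt d$, the design lies in the unit ball and is a mixture of uniform laws on cubes, each with covariance $\eta^2I/(12d)$. By Proposition~\ref{prop:spread} it is $K^{O(1)}$-spread. The rescaled coefficients have norm $2\sqrt{dm}\le K\sigma_0$. We work with the unscaled variables, and write $b=2e^{-m^2/8}$, which bounds $\Prob(|\varepsilon|>1/2)$.

\medskip\noindent\textit{The members are far apart.} Put $\chi_i=\prod_lS_{l,i_l}$. When $|\varepsilon|\le1/2$, we have $Y>m-1$ exactly when $\omega_l=S_{l,i_l}$ for all $l$. Given $S$ and $i$, the latter event has probability $2^{-m}(1+\chi_i)$. The $\chi_i$ are orthonormal and centered. Hence, for any $i^*\in\mathbb F^m$,
\[
\big|\E_A[\chi_{i^*}\mathbf 1(Y>m-1)]-2^{-2m}\,\mathbf 1(i^*\in A)\big|\le b.
\]
So distinct members are at distance at least $1/(2K)-2b>1/(3K)$ in the loss \eqref{eq:loss}. An output can be within $1/(6K)$ of at most one of them.

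\medskip\noindent\textit{A decomposition.} Let $g$ be the error density. With $\omega$ now averaged over all sign vectors, write $f_A=f_A^0+f_A^1$, where
\begin{gather*}
f_A^0=\ave_{i\in A}\,\ave_\omega\,g\Big(y-\sum_l\omega_lx_{l,i_l}\Big),\qquad f_A^1=\ave_{i\in A}h_i,\\
h_i=\ave_\omega\,\Big(\prod_l\omega_l\Big)\,g\Big(y-\sum_l\omega_lx_{l,i_l}\Big).
\end{gather*}
Define the conditional density $\bar f$ like $f_A^0$, but with $i$ averaged over all of $\mathbb F^m$. Let $\bar\E$ be its expectation.

In $f_A^0$ and $\bar f$ the signs of the covariates can be absorbed into $\omega$. The terms become $g(y-\sum_l\omega_l-\Delta)$, with $\Delta=\eta\sum_l\omega_lU_{l,i_l}$. Expand in $\Delta$ to order $\ell$. Each monomial involves at most $\ell$ of the indices $i_l$, so it has the same average over $A$ as over $\mathbb F^m$. Since $\|g^{(j)}\|_1\le\sqrt{j!}\,\sigma_0^{-j}$, the remainder has $L^1(dy)$ norm at most $(m\eta/\sigma_0)^{\ell+1}=K^{-\ell-1}$. Therefore, for every $x$ in the support of the design,
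\begin{equation}\label{eq:even}
\|f_A^0-\bar f\|_1\le2K^{-\ell-1}\le2^{-\ell^3}.
\end{equation}

If $i_l\ne i'_l$, changing the sign of $x_{l,i_l}$ preserves the design, negates $h_i$ and fixes $h_{i'}$. So the $h_i$, and hence the $f_A^1$, are orthogonal in $L^2(\Prob_X\otimes dy)$. Moreover $\|f_A^1\|_2^2\le\|g\|_2^2\le m$ and $\int_{|y|>m+1}|f_A^1|\,dy\le b$.

\medskip\noindent\textit{Counting queries.} Put $N=2^{\ell^3/4}$. For a query $\psi$, the function $\psi'=\psi\,\mathbf 1(|y|\le m+1)$ has $\|\psi'\|_2^2\le4m$. Bessel's inequality gives $\sum_A\langle\psi',f_A^1\rangle^2\le4m^2$. Thus $|\langle\psi',f_A^1\rangle|\le1/(2N)$ for all but $16m^2N^2$ cosets. For each of the others, \eqref{eq:even} gives
\[
|\E_A\psi-\bar\E\psi|\le1/(2N)+2^{-\ell^3}+b\le1/N.
\]
Consider an algorithm with at most $N$ queries and tolerance at least $1/N$. Let the adversary answer $\bar\E\psi$ whenever this is allowed, and $\E_A\psi$ otherwise. Fix the internal randomness of the algorithm. For all but $16m^2N^3$ cosets it receives the same answers and gives the same output, and this output is accurate for at most one coset. For a uniformly random coset, its success probability is therefore at most
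\[
(16m^2N^3+1)\,2^{-\ell^3+\ell^2}<1/2
\]
when $\ell$ is large. Since $N\ge K^{c\sqrt{\log K}}$ for an absolute $c>0$, the theorem follows. \qed

\end{document}
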